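# Simple zeros of Dedekind zeta functions of quadratic and cubic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that a positive proportion of the zeros of the Dedekind zeta function of any quadratic field are simple. We prove that the $L$-function of any holomorphic newform is non-zero at a positive proportion of the zeros of $\zeta(s)$. We also show that, with finitely many exceptions, the zeta function of a cubic field has infinitely many simple zeros on the critical line.

## 1. Introduction

For a number field $K$, let $N_K^s(T)$ count the simple zeros $\rho=\beta+i\gamma$ of $\zeta_K$ with $0<\gamma\le T$, and let $N_{K,0}^s(T)$ count those with $\beta=\frac12$. The total number of zeros in this range is $\asymp T\log T$.

### Previous results

*Quadratic fields.* Conrey, Ghosh and Gonek proved $N_K^s(T)\gg T^{6/11}$ in 1986 [CGG1], and obtained a positive proportion under the Riemann hypothesis [CGG2]. The best unconditional bound I know is $N_K^s(T)\gg T^{6/7-\varepsilon}$, due to Wu and Zhao [WZ]; see [Zh] for a conditional result. More than two thirds of the zeros of $\zeta$ are now known to be simple [AF]. This does not settle the problem, since the two factors of $\zeta_K$ might share their simple zeros.

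*Higher degree.* I know of no earlier result giving infinitely many non-trivial simple zeros of $\zeta_K$ for any field of degree at least 3. For cusp forms on $\mathrm{GL}(3)$, Booker [Bo1] obtained infinitely many zeros of odd order.

*Common zeros.* Two distinct primitive Dirichlet $L$-functions have different multiplicities at a positive proportion of their zeros [Fu]; see also [BP, BL]. For a newform $f$, the quotient $L(s,f)/\zeta(s)$ is known to have infinitely many poles [Ra, Bo1].

### New results

Call $G$ *basic* if it is one of the following:

- a primitive Dirichlet $L$-function, possibly $\zeta$ (degree $d=1$);
- the $L$-function of a holomorphic or weight-zero Maass newform, of any level and character, whose local parameters at all primes have modulus at most 1 (degree $d=2$).

The second class contains all holomorphic newforms and all forms attached to dihedral Artin representations. Call $F$ *admissible* if it is basic of degree 2, or a product of two distinct basic functions of degree 1. These one or two basic functions are its *factors*.

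**Theorem 1.** *Let $\psi\ne\xi$ be primitive characters. For large $T$, the function $L(s,\psi)$ has $\gg T\log T$ simple zeros $\rho$ with $T\le\gamma\le2T$ and $L(\rho,\xi)\ne0$. In particular, for every quadratic field $K$,*
$$N_K^s(T)\gg_K T\log T .$$

**Theorem 2.** *Let $\psi$ be primitive, and let $F$ be admissible and not have $L(s,\psi)$ as a factor. For large $T$, the function $L(s,\psi)$ has $\gg T\log T$ distinct zeros $\rho$ with $T\le\gamma\le2T$ and $F(\rho)\neq0$.*

**Theorem 3.** (a) *There is an absolute $c>0$ such that all but finitely many fields $K$ of degree 2 or 3 satisfy*
$$\limsup_{T\to\infty}\frac{N^s_{K,0}(T)}{T\log T}\ge c .$$
(b) *For each quadratic field $k$, all but finitely many quadratic extensions $K/k$ satisfy $\limsup N_K^s(T)/(T\log T)>0$.*

All three theorems are unconditional. I do not compute the proportions. The proof of Theorem 3 does not identify the exceptional fields, of which there are presumably none.

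### Method

Our first moment computation resembles the argument by which de Faveri [dF], building on [CG, Bo2, BMN], obtained a power of $T$ simple zeros for cusp forms (since improved in [PC]). He relates a sum over zeros to a difference of two additive twists, and combines several frequencies so that one twist drops out. He then expands the other into multiplicative twists, and uses a zero-density estimate in the twist aspect to show that its pole cannot be cancelled.

In §5 the pole is at $s=1$, with the combination of frequencies supplied by a mollifier. As in [dF], we use a zero-density estimate in the twist aspect, here to bound the error terms. Mollified sums over zeros go back to [CGG2]. To dispense with the Riemann hypothesis, we split each $L$-function into pieces lying in different $L^p$ spaces, matched to a density estimate near the critical line. Theorem 3 follows from the same mean values, which show that distinct mollified $L$-functions are asymptotically uncorrelated.

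## 2. Notation and Euler products

Put
$$\mathcal L=\log T,\qquad s_z=\tfrac12+\frac z{\mathcal L}+it,\qquad \|g\|_p=\Big(\frac1T\int_{T/2}^{3T}|g|^p\,dt\Big)^{1/p}.$$
Our norm bounds hold on any fixed interval $[aT,bT]$ with $a>0$, so translations of $t$ by $o(T)$ are harmless. Implied constants may depend on the $L$-functions and cutoffs, but exponents $C$ do not. "Negligible" means $O(T^{-A})$ for every $A$.

For basic $G$, let $\lambda_G$ and $\mu_G$ be the coefficients of $G$ and $1/G$, let $N_G$ be the conductor, and put $\bar G(s)=\overline{G(\bar s)}$. Then $G(s)=X_G(s)\bar G(1-s)$. For bounded $\sigma$ and large $t$, Stirling's formula gives
$$X_G(s)=\epsilon_GN_G^{1/2-s}X_0(s)^d\big(1+O(1/t)\big),\qquad X_0(s):=\Big(\frac t{2\pi}\Big)^{1/2-\sigma}e^{-it\log(t/2\pi e)+i\pi/4},\tag{2.1}$$
with $|\epsilon_G|=1$.

Call a function $u$ on the primes *regular* if, outside finitely many primes, it is a linear combination of products $\lambda_G\overline{\lambda_{G'}}$. Rankin–Selberg theory and non-vanishing at $s=1$ (see [IK, Ch. 5]) give, for $\Re z>0$,
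$$\sum_pu(p)p^{-1-z}=\langle u\rangle\log(1/z)+h_u(z),\qquad \langle\lambda_G\overline{\lambda_{G'}}\rangle=\mathbf 1_{G=G'},\tag{2.2}$$
where $h_u$ is holomorphic near $0$ and $\langle\cdot\rangle$ is linear.

**Lemma 1.** *Let $u_1,\dots,u_n$ be regular, $u=\sum u_j$, $\Re\ell_j\ge1$, and*
$$E_p=1+\sum_ju_j(p)p^{-1-\ell_j/\mathcal L}+O(p^{-3/2}).$$

(a) *We have $\prod_pE_p\ll(2+\sum|\ell_j|)^C\mathcal L^{\Re\langle u\rangle}$. If $u\equiv0$, the implied constant depends only on $n$, $\sup|u_j|$ and the $O$-constant.*

(b) *Suppose the $\ell_j$ are bounded, and each $E_p$ tends uniformly, as $T\to\infty$, to a limit $E_p^0$ independent of the $\ell_j$. Then*
$$\prod_pE_p=(c+o(1))\prod_j(\mathcal L/\ell_j)^{\langle u_j\rangle},$$
*with $c$ independent of the $\ell_j$. If no $E_p^0$ vanishes, then $c\neq0$. If $u\equiv0$, then $c=\prod E_p^0$.*

*Proof.* Splitting at $T^{1/|\ell|}$ and $T$, Mertens' estimates give $\sum_pp^{-1}|p^{-\ell/\mathcal L}-p^{-1/\mathcal L}|\ll\log(2+|\ell|)$. With (2.2), this proves (a). For (b), apply dominated convergence to $\prod_pE_p\exp(-\sum_ju_j(p)p^{-1-\ell_j/\mathcal L})$ and use (2.2). ∎

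## 3. Mean values

For $g=\lambda_G$ or $\mu_G$ and a smooth cutoff $V$, put
$$D[g,V](s)=\sum_ng(n)V\Big(\frac{\log n}{\mathcal L}\Big)n^{-s}.$$
Its *length* is $\max\operatorname{supp}V$. Only the values of $V$ on $[0,\infty)$ matter, so we may take $V$ compactly supported. As in [GT], Fourier inversion gives a complex measure $\omega$ on the line $\Re a=10$ with
$$V(v)e^{-zv}=\int e^{-av}\,d\omega(a),\qquad\int(2+|a|)^C|d\omega|\ll(2+|z|)^{C'}\max_{v\in\operatorname{supp}V}e^{-v\Re z}.\tag{3.1}$$
This expresses the coefficients of a product of such polynomials as an integral of multiplicative functions.

We quote three results, writing $\tau$ for the divisor function.

**(W)** Wu [Wu, Theorem 1.1(A)], extending [BCR]. Let $\chi$ be a fixed primitive character mod $q$. Let $a(n)\ll_\varepsilon n^\varepsilon$ be supported on $n\le T^\vartheta$ with $(n,q)=1$, where $\vartheta<17/33$. Then, for a constant $C_q$,
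$$\frac1T\int_T^{2T}\Big|L(\tfrac12+it,\chi)\sum_n\frac{\chi(n)a(n)}{n^{1/2+it}}\Big|^2dt=\frac{\varphi(q)}q\sum_{h,k}\frac{a(h)\overline{a(k)}}{[h,k]}\Big(\log\frac{T(h,k)^2}{hk}+C_q\Big)+o(1).$$

**(H)** Harcos [Ha, Theorem 1]. Let $f,f'$ be fixed holomorphic or Maass cusp forms, $a,b\ge1$ and $h\ne0$. If $U$ is supported on $x,y\asymp Y$ and $U^{(i,j)}\ll Y^{-i-j}$, then
$$\sum_{am-bn=h}\lambda_f(m)\lambda_{f'}(n)U(am,bn)\ll Y^{9/10+\varepsilon}.$$
The hypothesis $(a,b)=1$ in [Ha] is removed by dividing through by $(a,b)$.

**(K)** Weil's bound [KL, Theorem 9.2]. If $\chi$ is a character mod $c$ of conductor at most $q$, then
$$\Big|\sum_{x\bmod c}\chi(x)e\Big(\frac{mx+n\bar x}c\Big)\Big|\le\tau(c)\,(m,n,c)^{1/2}(cq)^{1/2}.$$

**Lemma 2.** *There is an absolute $\eta\in(0,10^{-3})$ with the following property. Let $P=P_0P_1$ and $Q=Q_0Q_1$, where $P_1,Q_1$ are Dirichlet polynomials supported on $n\le T^{3\eta}$ with coefficients $O(T^\eta)$. Suppose that $P_0$ and $Q_0$ are*

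- *both of the form $D[\lambda_G,V]$, with $d=2$ and length at most $1+3\eta$; or*
- *both of the form $D[\chi_1,V_1]D[\chi_2,V_2]$, with $\chi_1\ne\chi_2$ and each length at most $\frac12+3\eta$.*

*The data for $P_0$ and $Q_0$ may differ, and the cutoffs may depend on $T$ provided $V^{(j)}\ll_j\mathcal L^j$. Let $P(m),Q(n)$ be the coefficients. Then for fixed $W\in C_c^\infty(0,\infty)$ and fixed rational $\varpi>0$,*
$$\frac1T\int W\Big(\frac tT\Big)\varpi^{it}P(s_0)\overline{Q(s_0)}\,dt=\Big(\int W\Big)\sum_{m=\varpi n}\frac{P(m)\overline{Q(n)}}{\sqrt{mn}}+O(T^{-1/20}).$$

*Proof.* The pair $(m,n)$ carries the factor $\int W(u)(\varpi n/m)^{iTu}du$, which is negligible unless $|\log(\varpi n/m)|\le T^{\eta-1}$. Fix the indices in $P_1,Q_1$, and let $m',n'$ be those in $P_0,Q_0$. The remaining off-diagonal terms satisfy
$$am'-bn'=h,\qquad 1\le a,b,|h|\le T^{O(\eta)},\qquad m',n'=T^{1+O(\eta)}.$$
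For fixed $h$, the factor above is a Schwartz function of $T\log(1-h/am')$, so it stays bounded under all powers of $m'\partial/\partial m'$. Insert smooth dyadic partitions and remove the factor $(mn)^{-1/2}=T^{-1+O(\eta)}$. It then suffices to bound each smooth sum with fixed $a,b,h$ by $T^{9/10+O(\eta)}$. In the first case this is (H).

In the second case the equation is $an_1n_2-bn_3n_4=h$, with coefficient $\prod\chi_i(n_i)$, and every $n_i$ is $T^{1/2+O(\eta)}$. Let $q$ be the product of the conductors. Fix $n_3$, put $c=bqn_3$, and define
$$g(n_1,n_2)=\chi_1(n_1)\chi_2(n_2)\chi_4\Big(\frac{an_1n_2-h}{bn_3}\Big),$$
taken to be zero if the last argument is not an integer. This function has period $c$. Its support mod $c$ has at most $c\,bq|h|$ points, and on it $(n_i,c)\le bq|h|$ for $i=1,2$.

For units $x$ mod $c$ we have $g(xn_1,\bar xn_2)=\chi_1\bar\chi_2(x)g(n_1,n_2)$. Averaging over $x$, the Fourier transform of $g$ is
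$$\hat g(k_1,k_2)=\frac1{\varphi(c)}\sum_{n_1,n_2\bmod c}g(n_1,n_2)\sum_{\substack{x\bmod c\\(x,c)=1}}\chi_1\bar\chi_2(x)\,e\Big(\frac{k_1n_1x+k_2n_2\bar x}c\Big).$$
Hence $\hat g(0)=0$, and (K) gives $\hat g(k)\ll c^{1/2}T^{O(\eta)}$ for $0<|k|\le T^{O(\eta)}$. In Poisson summation over $n_1,n_2$, larger $k$ are negligible, and the remaining $\hat g(k)$ have weight at most $T^{O(\eta)}$. Summing over $n_3$ gives $T^{3/4+O(\eta)}$. ∎

**Lemma 3.** *Let $D_i=D[g_i,V_i]$ be boundedly many polynomials with $\sum_ig_i(p)=0$ for every prime $p$. Assume one of the following:*

1. *their total length is at most $1$;*
2. *$g_1$ is a primitive character $\chi$, and the others have total length at most $0.51$;*
3. *their product has the form $P$ of Lemma 2.*

*Then for $|z_i|\le\mathcal L$, uniformly for $V_i$ in bounded subsets of $C_c^\infty(\mathbb R)$,*
$$\Big\|\prod_iD_i(s_{z_i})\Big\|_2\ll\prod_i(2+|z_i|)^C\max_{v\in\operatorname{supp}V_i}e^{-v\Re z_i}.$$
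*In case 3 the implied constant is independent of the $L$-functions, once $T$ is large in terms of them.*

*Proof.* By (3.1), the coefficient of $n^{-1/2-it}$ is an integral of the multiplicative functions $g_{\mathbf a}$ obtained by convolving the $g_i(n)n^{-a_i/\mathcal L}$. Lemma 1(a), with $u\equiv0$, gives $\sum|g_{\mathbf a}(n)|^2/n\ll(2+|\mathbf a|)^C$ uniformly in the $L$-functions. Minkowski's inequality then gives the required bound for the diagonal. Case 1 follows from the mean value theorem for Dirichlet polynomials. Case 3 follows from Lemma 2, after dividing each $V_i(v)e^{-z_iv}$ by the maximum in the statement.

In case 2, Mellin inversion and a contour shift write $D_1(s_{z_1})$, up to a negligible error, as an integral of $L(s_{iu},\chi)$ over $|u|\le T^{1/2}$. The measure satisfies the bound in (3.1). After translating $t$, it suffices to bound $\|L(s_0,\chi)A\|_2$, where $A=\prod_{i\ge2}D_i(s_{z_i})$ and the $\Im z_i$ are now arbitrary.

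Write $A=\sum_{l\mid q^\infty}l^{-s_0}A_l$, with $A_l$ supported on integers prime to the conductor $q$. Apply (W) to each $A_l$, normalized as above. In the main term use (3.1) and
$$\log Y=\frac{\mathcal L}{2\pi i}\oint_{|y|=1}Y^{y/\mathcal L}\,\frac{dy}{y^2}.$$
With $g_{\mathbf a}$ now formed from the indices $i\ge2$, we obtain $O(\tau(l)^C\mathcal L)$ times an integral of the Euler products
$$\sum_{h,k}\frac{(g_{\mathbf a}\bar\chi)(h)\,\overline{(g_{\mathbf a'}\bar\chi)(k)}}{[h,k]}\Big(\frac{(h,k)^2}{hk}\Big)^{y/\mathcal L}.$$
Since $\sum_{i\ge2}g_i(p)=-\chi(p)$, here $\langle u\rangle=-1-1+1=-1$. So Lemma 1(a) cancels the factor $\mathcal L$. Finally, $\sum_{l\mid q^\infty}\tau(l)^Cl^{-1/2}$ converges. ∎

**Lemma 4.** *Let $V$ be real and smooth, equal to $1$ on $(-\infty,0]$ and to $0$ for large $v$. Put $V_\ell(v)=1-V(\ell-v)$ and $\ell(t)=\mathcal L^{-1}\log(N_G(t/2\pi)^d)$. For $t\asymp T$ and $\frac25\le\sigma\le2$,*
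$$G(s)=D[\lambda_G,V](s)+X_G(s)\overline{D[\lambda_G,V_{\ell(t)}](1-\bar s)}+O(T^{-1/3}).$$

*Proof.* Let $\check V(z)=-z^{-1}\int V'(v)e^{zv}dv$. The integral $\frac1{2\pi i}\int_{(c)}\check V(z)e^{-zv}dz$ equals $V(v)$ for $c>0$ and $V(v)-1$ for $c<0$. Thus
$$D[\lambda_G,V](s)=\frac1{2\pi i}\int_{(\mathcal L)}G(s+z/\mathcal L)\check V(z)\,dz.$$
Move to $\Re z=-1$, collecting $G(s)$. A pole of $G$, and the range $|z|>T^{1/100}$, contribute negligibly. Elsewhere (2.1) gives
$$G(s+z/\mathcal L)=X_G(s)e^{-z\ell(t)}\bar G(1-s-z/\mathcal L)\big(1+O(T^{-0.98})\big).$$
By the convexity bound $G\ll T^{0.61}$, the error contributes $O(T^{-1/3})$. In the main term, restore the full line, move to $\Re z=-3\mathcal L$, and integrate termwise. ∎

Fix $V$ equal to $1$ on $(-\infty,d/2]$ and to $0$ on $[d/2+\eta,\infty)$. Put $D_G=D[\lambda_G,V]$ and $D_G^*=D[\lambda_G,V_d]$. Let $\varepsilon_0=10^{-4}$ and $k_0=2/\varepsilon_0$. Let $\theta>0$ be a sufficiently small absolute constant, and fix a smooth $\phi\ge0$ supported in $[-\theta,\theta]$ with $\phi(0)=1$. Define
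$$M_G=D[\mu_G,\phi],\qquad Z_G=D[\lambda_G,\phi].$$

**Lemma 5.** *Fix $A>0$. Let $-A\le x\le\mathcal L/2+A$ and $|z|\le|x|+A$.*

(a) *With $\|R\|_{4/d}\ll\mathcal L^{-1}e^{-dx/4}$, we have*
$$G(s_x)M_G(s_z)=\big(D_G(s_x)+X_G(s_x)\overline{D_G^*(s_{-x})}\big)M_G(s_z)+R.$$

(b) *We have $|G(s_x)M_G(s_z)|\le\sum_{k=2/d}^{k_0}U_k$, where $\|U_k\|_{2k}\ll e^{(\varepsilon_0-1/(2k))x}$.*

*Proof.* Let $D=D[\lambda_G,V_1]$ for any cutoff $V_1$. Lemma 3, applied to $(DM_G)^k$, bounds $\|DM_G\|_{2k}$ in two situations:

- $k=2/d$ and $D$ has length at most $d/2+3\eta$ (case 2 if $d=1$, case 3 if $d=2$);
- $D$ has length at most $1/k-\theta$ (case 1).

Since $|X_G(s_x)|\asymp e^{-dx}$, the dual term in (a) has $L^{4/d}$ norm
$$\ll(2+|x|)^Ce^{(-d/2+\eta+\theta)x}\ll e^{-dx/4}.$$
Also $\ell(t)=d+O(1/\mathcal L)$, so
$$\big|D[\lambda_G,V_{\ell(t)}]-D_G^*\big|\le\int_{|\ell-d|\ll1/\mathcal L}\big|D[\lambda_G,V'(\ell-\cdot)]\big|\,d\ell .$$
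This difference therefore contributes the same bound with an extra factor $\mathcal L^{-1}$. The error in Lemma 4 contributes $O(T^{-1/3+2\theta})$. This proves (a).

For (b), include the dual term and $R$ in $U_{2/d}$. The open intervals
$$I_{2/d}=\Big(\frac d4-\frac{\varepsilon_0}2,\ \frac d2+2\eta\Big),\qquad I_k=\Big(\frac1{2k}-\frac{\varepsilon_0}2,\ \frac1k\Big)\quad(2/d<k\le k_0)$$
cover $[0,d/2+\eta]$. Split $D_G$ by a fixed partition of unity subordinate to them, and bound the $k$th piece times $M_G$ in $L^{2k}$. For $\theta$ small this gives the claim. ∎

## 4. Zeros near the critical line

From now on $L(s)=L(s,\psi)$ has conductor $q$, and $X=X_L$. For integers $j\ge0$, let $\nu_j(t)$ count with multiplicity the zeros of $L$ satisfying
$$|\gamma-t|\le1/\mathcal L,\qquad j\le|\beta-\tfrac12|\,\mathcal L<j+1.$$
We need a Selberg-type density estimate with exponent greater than 1. For $\zeta$ and $p=1$, such an estimate is due to Conrey [Co].

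**Lemma 6.** *For fixed $p\ge1$, we have $\|\nu_j\|_p\ll(j+2)e^{-1.01j/p}$.*

*Proof.* Let $M^*=D[\mu_L,\phi^*]$ have length $0.51$, with $\phi^*=1$ on $[0,0.508]$, and put $H=LM^*-1$. Apply Lemma 4 with a cutoff equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. The dual sum is empty, so $L=D+O(T^{-1/3})$. Case 2 of Lemma 3 gives $\|(DM^*)(s_0)\|_2\ll1$.

The coefficients of $DM^*-1$ are supported on $T^{0.508}<n\le T^4$. Choose a smooth $U$ supported in $[0.506,5]$ and equal to $1$ on $[0.508,4]$. Write $U(v)e^{-xv}=\int\hat U_x(u)e^{-iuv}du$. Then
$$(DM^*-1)(s_x)=\int\hat U_x(u)\,(DM^*)(s_{iu})\,du ,$$
and the range $|u|>T^{1/2}$ is negligible. The mean value theorem gives $\|M^*(s_x)\|_2\ll\mathcal L\max(1,e^{-x})$. Hence, by Minkowski's inequality,
$$\|H(s_x)\|_2\ll\begin{cases}e^{-0.505x},&0\le x\le0.6\mathcal L,\\ e^{6|x|},&-\mathcal L/10\le x\le0.\end{cases}\tag{4.1}$$

Zeros are symmetric about the critical line, so we need only count those with $\beta\ge\frac12$. At a zero, $H=-1$. By subharmonicity, $\nu_j(t)\ge1$ implies that $|H(s_z)|^2$ has integral $\gg1$ over $|z-j|\le3$. By (4.1), this happens on a set of $t$ of measure $O(Te^{-1.01j})$.

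Next let $j+2\le A\le\mathcal L/100$. By (4.1), subharmonicity and Chebyshev's inequality, outside a set of measure $O(Te^{-1.01A})$ we have
$$|H(s_A)|\le\tfrac12,\qquad\max_{|z-A|\le4A}|H(s_z)|\le e^{30A}.$$
Jensen's formula then shows that $1+H(s_z)$ has $O(A)$ zeros in $|z-A|\le2A$, so $\nu_j(t)\ll A$. For $A>\mathcal L/100$ this bound holds for all $t$, because $\nu_j\ll\mathcal L$. Integrating these tail bounds proves the lemma. ∎

Let $\mathcal S$ be a set of zeros with $T\le\gamma\le2T$, and let $E$ be the set of $t$ within $1/\mathcal L$ of their ordinates. For holomorphic $g$, the mean value inequality on discs of radius $1/\mathcal L$ gives
$$\sum_{\substack{\rho\in\mathcal S\\ j\le|\beta-1/2|\mathcal L<j+1}}|g(\rho)|\le T\mathcal L\int_{||x|-j|\le2}\|g(s_x)\,\nu_j\mathbf 1_E\|_1\,dx.\tag{4.2}$$
Here and below, sums over zeros are taken with multiplicity.

## 5. A first moment

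We treat Theorems 1 and 2 together.

- **Case I** (Theorem 1): $r=2$, $F=L\,L_\xi$ with $L_\xi=L(\cdot,\xi)$, and $M_1=M_{L_\xi}$.
- **Case II** (Theorem 2): $r=1$, and $M_1=Z_L\prod_GM_G$, where $G$ runs over the factors of $F$.

Let $M_2=M_{\bar L}$. Write $m_1,m_2,\lambda$ for the coefficients of $M_1,M_2,F$, and $N$ for the conductor of $F$. Define
$$Y(s)=-\frac1{\mathcal L}\frac{\bar L'}{\bar L}(1-s),\qquad w(s)=Y(s)^{r-1}\frac{F(s)}{X(s)}M_1(s)M_2(1-s).$$
In Case I this is
$$w(s)=-\mathcal L^{-1}\bar L'(1-s)L_\xi(s)M_1(s)M_2(1-s).$$
So in both cases $w$ is holomorphic for $t>0$, and every zero of $L$ with $w(\rho)\ne0$ is of the kind counted in the theorem.

**Proposition 7.** *Let $\Phi\ge0$ be smooth, non-zero and supported in $[1,2]$. There is a constant $c\ne0$ such that*
$$\sum_\rho w(\rho)\Phi(\gamma/T)=(c+o(1))T\mathcal L.$$

### Step 1: two additive twists

At a zero of $L$, the residue of $Y$ is the multiplicity divided by $\mathcal L$. On the rectangle $-\frac18\le\sigma\le\frac98$, $T\le t\le2T$, convexity gives $w\ll T^{2/3}$. The partial fraction expansion of $\bar L'/\bar L$ gives $\iint|Y|\ll T$ there. The Cauchy–Green formula for $\Phi(t/T)Y(s)w(s)$ therefore yields
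$$\frac1{\mathcal L}\sum_\rho w(\rho)\Phi(\gamma/T)=I_+-I_-+O(T^{2/3}),\qquad I_\pm=\frac1{2\pi}\int\Phi(t/T)\,(Yw)(\sigma_\pm+it)\,dt,$$
where $\sigma_+=\frac98$ and $\sigma_-=-\frac18$.

For $|\alpha_i|\le1$, define $I_\pm(\alpha)$ by replacing $Y^r$ with $\prod_{i\le r}\bar L(1-s-\alpha_i/\mathcal L)/\bar L(1-s)$. Then
$$I_\pm=\partial_{\alpha_1}\cdots\partial_{\alpha_r}I_\pm(\alpha)\big|_{\alpha=0}.$$
By Cauchy's formula it suffices to evaluate $I_\pm(\alpha)$ with a uniform error $o(T)$.

For $y>0$ and $\Psi$ in a bounded subset of $C_c^\infty(0,\infty)$, stationary phase at $t=2\pi y$ gives
$$\frac1{2\pi}\int\Psi(t/T)X_0(\tfrac98+it)^{-1}y^{-9/8-it}dt=e(-y)\Psi(2\pi y/T)+O(T^{5/8}y^{-9/8}).$$
On the right line, apply the functional equation to $\bar L$ and use this formula. On the left line, apply the functional equation to $F$ and use the conjugate formula. By (2.1) we get $I_\pm(\alpha)=c_\pm S_\pm+O(T^{2/3})$, with constants $c_\pm\neq0$ and
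$$S_\pm=\sum_{h,k}\frac{m(h)m'(k)}k\sum_nb(n)\,e\Big(\mp\frac{\varpi hn}k\Big)\Psi\Big(\frac{2\pi\varpi hn}{kT}\Big).$$
Writing $\mathcal B(s)=\sum b(n)n^{-s}$, the data are:

| sign | $\mathcal B(s)$ | $(m,m')$ | $\varpi$ | $\Psi(u)$ |
|---|---|---|---|---|
| $+$ | $F(s)\prod_i\frac{L(s+\alpha_i/\mathcal L)}{L(s)}$ | $(m_1,m_2)$ | $1/q$ | $\Phi(u)(qTu/2\pi)^{\sum\alpha_i/\mathcal L}$ |
| $-$ | $\bar F(s)\prod_i\frac{\bar L(s-\alpha_i/\mathcal L)}{\bar L(s)}$ | $(m_2,m_1)$ | $q/N$ | $\Phi(u)$ |

### Step 2: multiplicative twists

Let $\chi$ run over primitive characters, with conductor $R$ and Gauss sum $\mathfrak g(\chi)$. The evaluation of Gauss sums of induced characters gives, for rational $y>0$,
$$e(\mp y)=\sum_\chi\frac{\chi(\mp1)\mathfrak g(\bar\chi)}{\varphi(R)}\prod_p\kappa_p(\operatorname{ord}_py).$$
For $p\mid R$, we have $\kappa_p(j)=\mathbf 1_{j=-\operatorname{ord}_pR}$. For $p\nmid R$,
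$$\kappa_p(j)=\chi(p)^j\ \ (j\ge0),\qquad\kappa_p(-1)=-\frac{\bar\chi(p)}{p-1},\qquad\kappa_p(j)=0\ \ (j\le-2).$$

Let $\mathcal B(s,\chi)=\sum b(n)\chi(n)n^{-s}$, with Euler factors $\mathcal B_p$. Put
$$g_p(j)=\mathcal B_p^{-1}\sum_{i\ge0}b(p^i)\kappa_p(i+j)p^{-(i+j)s},\qquad\mathcal M_\chi(s)=\sum_{h,k}\frac{m(h)m'(k)}k\prod_pg_p\Big(\operatorname{ord}_p\frac{\varpi h}k\Big).$$
With $\tilde\Psi$ the Mellin transform, Mellin inversion gives
$$S_\pm=\sum_\chi\frac{\chi(\mp1)\mathfrak g(\bar\chi)}{\varphi(R)}\cdot\frac1{2\pi i}\int_{(1+2/\mathcal L)}\tilde\Psi(s)\Big(\frac T{2\pi}\Big)^s\mathcal B(s,\chi)\mathcal M_\chi(s)\,ds.\tag{5.1}$$

Let $\frac34\le\sigma\le1+2/\mathcal L$. For $p\nmid R$, we have $g_p(j)=(\chi(p)p^{-s})^j$ if $j\ge0$, and $g_p(j)\ll(1+|j|)^Cp^{C|j|/\mathcal L}$ if $j<0$. For $p^e\,\|\,R$, we have $g_p(j)=b(p^{-e-j})p^{es}$ if $j\le-e$, and $g_p(j)=0$ otherwise.

So if $\varpi h/k=u/v$ in lowest terms, then $\prod g_p\ll\mathbf 1_{R\mid v}\,R\,\tau(v)^Cu^{-\sigma}$. Extracting $(h,k)$ and summing gives
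$$\mathcal M_\chi(s)\ll\tau(R)^C\mathcal L^CT^{3\theta(1-\sigma)}.\tag{5.2}$$
Only $R\ll T^{3\theta}$ occur, and each $\chi$ contributes $O(TR^{-1/3}\mathcal L^C)$ to (5.1).

### Step 3: zero density in the twist aspect

The denominator of $\mathcal B(s,\chi)$ involves only $L(s,\psi\chi)$, or only $L(s,\bar\psi\chi)$. Call $\chi$ *bad* if this function has a zero with $\beta\ge0.99$ and $|\gamma|\le2R\mathcal L$. Montgomery's theorem [Mo, Theorem 12.2] implies that, for $\sigma\ge\frac45$,
$$\sum_{R\le Q}\ \sum_{\chi\bmod R\ \mathrm{primitive}}N(\sigma,U,\chi)\ll(Q^2U)^{3(1-\sigma)}\log^{14}(QU).$$
So $O(Q^{1/10}\mathcal L^{15})$ characters with $R\le Q\le T$ are bad. For a large fixed $A$, the bad characters with $R>\mathcal L^A$ therefore contribute $o(T)$.

For every other $\chi$, move the part $|t|\le R\mathcal L$ of the contour to the left:

- to $\sigma=0.995$ if $R>\mathcal L^A$;
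- to $\sigma=1-\mathcal L^{-1/2}$ if $R\le\mathcal L^A$, as the classical zero-free region and Siegel's theorem allow.

On the new contours $\mathcal B(s,\chi)\ll(R\mathcal L)^C$. For the numerator this is convexity. For the denominator it follows from Borel–Carathéodory in the first case, and from the standard bound in the zero-free region in the second.

By (5.2), the new vertical segments contribute in total
$$\ll T^{0.995+O(\theta)}+T\mathcal L^{O(1)}e^{-\sqrt{\mathcal L}/2}=o(T).$$
The horizontal segments and tails contribute $o(T)$ by the rapid decay of $\tilde\Psi$. What remains are residues in $|s-1|\le1/\mathcal L$. They occur only for the fixed finite set of $\chi$ for which a twisted numerator has a pole.

### Step 4: the surviving pole

Write each residue term as an integral over $s=1+z/\mathcal L$ with $|z|=2$. In each factor of $M_1$ and $M_2$, insert $\phi(v)=\int e^{-av}d\omega(a)$ from (3.1). Note that
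$$\int d\omega=1,\qquad\int a^{-1}d\omega=\int_0^\infty\phi=:\phi_0>0 .$$
Now $m,m'$ are multiplicative, and $\mathcal M_\chi$ becomes an absolutely convergent product $\prod E_p$. For $p\nmid RqN$,
$$E_p=1+m(p)\chi(p)p^{-s}+\frac{m'(p)}p\big(m(p)+b(p)-\bar\chi(p)p^{s-1}\big)+O(p^{-3/2}).$$

Lemma 1 applies to this product. The factor $\mathcal B(s,\chi)$ is a quotient of $L$-functions, and $|z\pm\alpha_i|\ge1$. The Laurent expansions at $1$ show that it obeys the same formulas, with a non-zero constant. The exponents for $\mathcal B(s,\chi)\prod E_p$ can therefore be read from the combined coefficient of $1/p$:
$$\big(b(p)+m(p)\big)\big(\chi(p)p^{-z/\mathcal L}+m'(p)\big)-m'(p)\bar\chi(p)p^{z/\mathcal L}.\tag{5.3}$$
Lemma 1(a) also justifies taking limits under the integrals against $\omega$.

With all shifts set to zero, $m_1(p)=\psi(p)-\lambda(p)$ and $m_2(p)=-\bar\psi(p)$. So (5.3) becomes
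$$1-|\chi-\bar\psi|^2\quad\text{for }S_+,\qquad\qquad1-|\chi+\psi-\lambda|^2\quad\text{for }S_-.$$
By (2.2), the residue term is $O(T/\mathcal L)$ unless the combination inside the absolute value vanishes identically. This leaves $\chi=\bar\psi$ in $S_+$ and, in Case I only, $\chi=\xi$ in $S_-$.

For the latter, $m'(p)=-\xi(p)p^{-a/\mathcal L}$. Every term of (5.3) involving $\alpha$ is then a multiple of $\bar\psi\xi(p)$, and $\langle\bar\psi\xi\rangle=0$. By Lemma 1(b), $S_-=c'T+o(T)$ with $c'$ independent of $\alpha$. Differentiating gives $I_-=o(T)$ in both cases.

Now take $\chi=\bar\psi$ in $S_+$. Here $m'(p)=-\bar\psi(p)p^{-a'/\mathcal L}$, and
$$b(p)+m(p)=\psi(p)\big(p^{-\alpha_1/\mathcal L}+p^{-\alpha_2/\mathcal L}-1\big)+(\text{terms in }\lambda_G(p)\text{ with }G\ne L).$$
In Case II, $\alpha_2$ stands for the Fourier variable $a$ attached to $Z_L$. Lemma 1(b) gives
$$\mathcal B(s,\chi)\prod_pE_p=(c''+o(1))\,\mathcal L\,\frac z{a'(a'-z)}\prod_{i=1}^2\frac{a'+\alpha_i}{z+\alpha_i}.\tag{5.4}$$

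To see that $c''\ne0$, set all shifts to zero. Then $b*m=\psi$ and $m'=\mu\bar\psi$. For $p^e\,\|\,q$ we get $\mathcal B_pE_p^0=p^e$. For $p\nmid q$ we get
$$\mathcal B_pE_p^0=\sum_{i\ge0}p^{-i}-\frac1p\Big(-\frac p{p-1}+\sum_{i\ge0}p^{-i}\Big)=\frac p{p-1}.$$
None of these vanishes.

Finally,
$$\tilde\Psi(s)\Big(\frac T{2\pi}\Big)^s\sim\frac T{2\pi}\,e^{z+\sum_{i\le r}\alpha_i}\int\Phi,\qquad\partial_\alpha\Big(e^\alpha\frac{a'+\alpha}{z+\alpha}\Big)\Big|_{\alpha=0}=\frac{a'}z\Big(1+\frac1{a'}-\frac1z\Big).$$
By (5.4), $I_+/T$ tends to a non-zero constant times the $\omega$-integral of
$$\operatorname*{Res}_{z=0}\frac{a'e^z}{z(a'-z)}\Big(1+\frac1{a'}-\frac1z\Big)^2=-\frac12-\frac1{a'}\qquad\text{(Case I)},$$
$$\operatorname*{Res}_{z=0}\frac{(a+a')e^z}{(a+z)(a'-z)}\Big(1+\frac1{a'}-\frac1z\Big)=-\frac1a-\frac1{a'}\qquad\text{(Case II)}.$$
These integrals are $-\frac12-\phi_0$ and $-2\phi_0$. Both are non-zero, which proves Proposition 7. ∎

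## 6. Proof of Theorems 1 and 2

Let $|x|\le\mathcal L/2+2$. By (2.1),
$$|G(s_x)|\asymp e^{d(|x|-x)/2}|G(s_{|x|})|,\qquad|X(s_x)|^{-1}\asymp e^x.$$
Also $|M_2(1-s_x)|=|M_L(s_{-x})|$. In Case II, therefore,
$$|w(s_x)|\ll e^{|x|}\,|Z_L(s_x)M_L(s_{-x})|\prod_G|G(s_{|x|})M_G(s_x)|.$$
For $\theta$ small, case 1 of Lemma 3 gives
$$\|Z_L(s_x)M_L(s_{-x})\|_{2k_0}\ll e^{(\varepsilon_0-1/(2k_0))|x|}.$$

In Case I, Cauchy's formula gives
$$|w(s_x)|\le|L_\xi(s_x)M_{L_\xi}(s_x)|\cdot\frac1{2\pi}\oint_{|y|=1}|L(s_{y-x})M_L(s_{-x})|\,|dy| .$$
Reflecting the $L$-functions to the right of the critical line again costs $O(e^{|x|})$ in total. The shift $\Im y$ is absorbed by translating $t$.

Apply Lemma 5(b) to each $L$-function, and then Hölder's inequality. The reciprocals of the exponents sum to at most $\frac12+\frac1{2k_0}<\frac23$. So in both cases $|w(s_x)|$ is at most a sum of $O(1)$ functions $W$, each satisfying
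$$\|W\|_p\ll e^{(1/p'+3\varepsilon_0)|x|}$$
for some $p\ge\frac32$ from a fixed finite set, where $1/p+1/p'=1$.

Let $\mathcal S$ be the set of zeros of $L$ with $T\le\gamma\le2T$ and $w(\rho)\ne0$. Suppose it has $\delta T\mathcal L$ distinct elements. Then the set $E$ in (4.2) has measure at most $2\delta T$. For $||x|-j|\le2$, Lemma 6 gives the two bounds
$$\|W\nu_j\mathbf 1_E\|_1\le\|W\|_p\|\nu_j\|_{p'}\ll(j+2)e^{(3\varepsilon_0-0.01/p')j}\ll e^{-j/500},$$
$$\|W\nu_j\mathbf 1_E\|_1\ll\|W\|_p\|\nu_j\|_6\|\mathbf 1_E\|_6\ll e^{2j}\delta^{1/6}.$$
Proposition 7 and (4.2) now imply
$$1\ll\sum_{j\ge0}\min\big(e^{-j/500},\,e^{2j}\delta^{1/6}\big).$$
The right side tends to $0$ with $\delta$. Hence $\delta\gg1$, which proves both theorems. For a quadratic field, take $\psi=1$ and let $\xi$ be the character of the field. ∎

## 7. Proof of Theorem 3

**Proposition 8.** *For each $\varepsilon>0$ there is $B$ with the following property. Let $F_1,\dots,F_B$ be admissible, no two having a common factor. Then for all large $T$, at most $\varepsilon T\log T$ zeros of $\zeta$ with $T\le\gamma\le2T$ are zeros of every $F_i$.*

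*Proof.* Take $L=\zeta$. By Lemma 6 with $p=1$, there is an integer $A=A(\varepsilon)$ such that at most $\varepsilon T\mathcal L/2$ of the zeros have $|\beta-\frac12|\ge A/\mathcal L$. After discarding at most half of the $F_i$, we may assume that all have the same number of factors $G_{il}$. Put $\mathfrak M_i=\prod_lM_{G_{il}}$ and
$$g=\frac1B\sum_{i\le B}(F_i\mathfrak M_i-1).$$
We claim that, uniformly for $|x|\le A+2$,
$$\|g(s_x)\|_2\le C_AB^{-1/2}+o(1),\tag{7.1}$$
where $C_A$ is independent of $B$ and of the $F_i$. Since $g=-1$ at a common zero, (4.2), Cauchy–Schwarz and Lemma 6 then bound the remaining common zeros by $O_A(B^{-1/2}+o(1))\,T\mathcal L$. This proves the proposition for $B$ large.

To prove (7.1), use Lemma 5(a) and Hölder's inequality. They give $(F_i\mathfrak M_i)(s_x)=\sum_Iu_{i,I}+o(1)$ in $L^2$, where $I$ runs over the subsets of the indices $l$ and
$$u_{i,I}=\mathfrak M_i(s_x)\prod_{l\notin I}D_{G_{il}}(s_x)\prod_{l\in I}X_{G_{il}}(s_x)\overline{D^*_{G_{il}}(s_{-x})}.$$
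Since $|X_G(s_x)|=e^{-dx}+o(1)$, case 3 of Lemma 3 gives $\|u_{i,I}\|_2\ll_A1$ for large $T$, with a constant independent of $F_i$.

Fix a non-negative $W\in C_c^\infty(0,\infty)$ with $W\ge1$ on $[\frac12,3]$, and take inner products against $W(t/T)\,dt/T$. Let $i\ne j$. By (2.1),
$$u_{i,I}\overline{u_{j,I}}=(c+o(1))\,\varpi^{it}P\overline Q,$$
where $c\ll_A1$, $\varpi$ is a ratio of conductors, and
$$P=\mathfrak M_i(s_x)\prod_{l\notin I}D_{G_{il}}(s_x)\prod_{l\in I}D^*_{G_{jl}}(s_{-x}).$$
The polynomial $Q$ is the same with $i$ and $j$ exchanged. All the factors of $F_i$ and $F_j$ are distinct, so Lemma 2 reduces the inner product to its diagonal. By (3.1), the diagonal is an integral of Euler products as in Lemma 1, with
$$u=-\Big|\sum_{l\in I}(\lambda_{G_{jl}}-\lambda_{G_{il}})\Big|^2 .$$

If $I\neq\emptyset$, then $\langle u\rangle\le-2$, and the inner product is $o(1)$.

If $I=\emptyset$, then $c=\varpi=1$, $u\equiv0$ and every $E_p^0=1$. Each individual prime coefficient is $\pm\lambda_G\overline{\lambda_{G'}}$ with $G\ne G'$, and so has mean zero. By Lemma 1(b), the inner product tends to $\int W$. Integration by parts shows that the inner product of $u_{i,\emptyset}$ with $1$ also tends to $\int W$.

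Thus the family $(u_{i,\emptyset}-1)_i$, and each family $(u_{i,I})_i$ with $I\ne\emptyset$, is asymptotically orthogonal with norms $O_A(1)$. There are at most four families, and (7.1) follows. ∎

*Proof of Theorem 3.* For a cubic field $K$, the quotient $F_K=\zeta_K/\zeta$ is admissible. If $K$ is cyclic, it is $L(s,\xi)L(s,\bar\xi)$ for a cubic character $\xi$. Otherwise it is a dihedral Artin $L$-function, which by Hecke and Maass belongs to a newform of weight one or a Maass newform of eigenvalue $\frac14$.

Any factor of $F_K$ determines the absolute discriminant of $K$, so it occurs for only finitely many $K$. Hence every infinite set of cubic fields contains $B$ fields whose $F_K$ have no common factors.

By Levinson's method, as observed by Heath-Brown [HB] and Selberg, $\zeta$ has at least $c_0T\mathcal L$ simple critical zeros with $T\le\gamma\le2T$, for an absolute $c_0>0$. Apply Proposition 8 with $\varepsilon=c_0/2$. For every large $T$, one of the $B$ functions $F_K$ is non-zero at $c_0T\mathcal L/(2B)$ or more of these zeros. They are simple critical zeros of $\zeta_K$. So the $B$ fields cannot all have $\limsup N^s_{K,0}(T)/(T\log T)<c_0/(5B)$. This proves (a) for cubic fields.

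For quadratic fields, group the fields in pairs and apply the same argument to the products $L(s,\chi_K)L(s,\chi_{K'})$.

For (b), the quotient $\zeta_K/\zeta_k$ is either a cuspidal dihedral $L$-function or a product of two distinct Dirichlet $L$-functions. So it is admissible, and for fixed $k$ each factor again occurs for only finitely many $K$. Repeat the argument with the $\gg_kT\mathcal L$ zeros of $\zeta$ that Theorem 1 shows to be simple zeros of $\zeta_k$. ∎

## References

- [AF] L. Alpöge, R. Furman, *More than two thirds of the zeta zeros are simple and on the critical line*, arXiv:2608.13637.
- [BCR] S. Bettin, V. Chandee, M. Radziwiłł, *The mean square of the product of the Riemann zeta-function with Dirichlet polynomials*, J. reine angew. Math. 729 (2017).
- [BL] W. Banks, K. Loftus, *Unshared zeros of Dirichlet L-functions*, arXiv:2607.22930.
- [BMN] A. Booker, M. Milinovich, N. Ng, *Quantitative estimates for simple zeros of L-functions*, Mathematika 65 (2019).
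- [Bo1] A. Booker, *L-functions as distributions*, Math. Ann. 363 (2015).
- [Bo2] A. Booker, *Simple zeros of degree 2 L-functions*, J. Eur. Math. Soc. 18 (2016).
- [BP] E. Bombieri, A. Perelli, *Distinct zeros of L-functions*, Acta Arith. 83 (1998).
- [CG] J. B. Conrey, A. Ghosh, *Simple zeros of the Ramanujan τ-Dirichlet series*, Invent. Math. 94 (1988).
- [CGG1] J. B. Conrey, A. Ghosh, S. M. Gonek, *Simple zeros of the zeta function of a quadratic number field. I*, Invent. Math. 86 (1986).
- [CGG2] J. B. Conrey, A. Ghosh, S. M. Gonek, *Simple zeros of the zeta-function of a quadratic number field. II*, Progr. Math. 70 (1987).
- [Co] J. B. Conrey, *At least two fifths of the zeros of the Riemann zeta function are on the critical line*, Bull. Amer. Math. Soc. 20 (1989).
- [dF] A. de Faveri, *Simple zeros of GL(2) L-functions*, arXiv:2109.15311.
- [Fu] A. Fujii, *On the zeros of Dirichlet L-functions (V)*, Acta Arith. 28 (1976).
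- [GT] B. Green, T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010), Appendix D.
- [Ha] G. Harcos, *An additive problem in the Fourier coefficients of cusp forms*, Math. Ann. 326 (2003).
- [HB] D. R. Heath-Brown, *Simple zeros of the Riemann zeta-function on the critical line*, Bull. London Math. Soc. 11 (1979).
- [IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.
- [KL] A. Knightly, C. Li, *Kuznetsov's trace formula and the Hecke eigenvalues of Maass forms*, Mem. Amer. Math. Soc. 224 (2013).
- [Mo] H. L. Montgomery, *Topics in Multiplicative Number Theory*, Lecture Notes in Math. 227, 1971.
- [PC] A. Pearce-Crump, *The sixth moment of a degree two L-function of arbitrary level*, arXiv:2609.39706.
- [Ra] R. Raghunathan, *A comparison of zeros of L-functions*, Math. Res. Lett. 6 (1999).
- [Wu] X. Wu, *The twisted mean square and critical zeros of Dirichlet L-functions*, Math. Z. 293 (2019); arXiv:1802.09704.
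- [WZ] X. Wu, L. Zhao, *On simple zeros of the Dedekind zeta-function of a quadratic number field*, Mathematika 65 (2019).
- [Zh] W. Zhang, *A note on simple zeros related to Dedekind zeta functions*, arXiv:2310.07360.
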